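\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\renewcommand{\Re}{{\rm Re}}
\renewcommand{\Im}{{\rm Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hh}{\mathbb{H}^2}
\newcommand{\lt}{{\mathcal L}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\len}{{\rm len}}
\newcommand{\EG}{\boldsymbol{\Gamma}}
\newcommand{\half}{{\textstyle\frac12}}
\numberwithin{equation}{section}

\begin{document}
\title[Limit multiplicities and real resonances]{Limit multiplicities and real resonances for covers of convex co-compact surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a convex co-compact hyperbolic surface with limit set of dimension $\delta$. Let $X_n$ be finite covers of $X$ converging to an invariant random subgroup $\nu$ with critical exponent $\delta(\nu)$. We show that the resonances of $X_n$ have density zero to the right of $\max(\delta/2,\delta(\nu))$. If $\nu$ is non-trivial, we prove a limit multiplicity formula at this edge: near $\delta(\nu)$ the resonances equidistribute with respect to a non-zero measure on the real axis. As a consequence, resonances have density zero beyond $\delta/2$, as they do for congruence covers, if and only if the covers have few short geodesics. The main tool is a min-max principle for real resonances, valid for all $s>0$. It also extends the topological bound of Otal and Rosas from eigenvalues to resonant states.
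\end{abstract}

\tableofcontents

\section{Introduction and results}

The arithmetic of thin groups has led to a detailed study of resonances in families of covers of a fixed hyperbolic surface of infinite area. For covers of a compact surface, the limiting distribution of the spectrum is given by the theorem of DeGeorge and Wallach \cite{DW} and its extension to Benjamini--Schramm limits \cite{7S}. These results depend on self-adjointness. Resonances solve a non-self-adjoint problem, and for such problems local convergence does not in general imply convergence of the spectrum.

We first fix the setting. Let $\Gamma\subset PSL_2(\R)$ be a non-elementary, torsion-free, convex co-compact group such that $X=\Gamma\backslash\hh$ has infinite area. The surface $X$ is a compact core $N$ with funnels attached. For a subgroup $H\subset\Gamma$ we write $\delta(H)$ for the critical exponent of its Poincar\'e series, and we set $\delta=\delta(\Gamma)\in(0,1)$. If $Y$ is a finite cover of $X$, the resolvent
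$$R_Y(s)=(\Delta-s(1-s))^{-1}:C_0^\infty(Y)\to C^\infty(Y)$$
continues meromorphically to $\C$. Its poles, repeated according to multiplicity, form the set $\mathcal R_Y$ of {\it resonances}, which lies in $\{\Re(s)\le\delta\}$. Those in $\{\Re(s)>\half\}$ are real and come from $L^2$ eigenvalues. The others are not visible in the $L^2$ spectrum. We refer to \cite{Bor} for all of this, and we set
$$\mathcal M_Y(\sigma,T):=\#\{s\in\mathcal R_Y\ :\ \Re(s)\ge\sigma,\ |\Im(s)-T|\le1\}.$$

\bigskip\noindent
Two opposite types of families have been studied.
\begin{itemize}
\item For congruence covers of prime level of a subgroup of $PSL_2(\Z)$, Jakobson and Naud \cite{JN} proved that $\mathcal M_Y(\sigma,T)$ is smaller than the degree by a power whenever $\sigma>\delta/2$. Pohl and Soares \cite{PS} extended this to arbitrary covers, with a saving that is exponential in the systole. For random covers, Calder\'on, Magee and Naud \cite{CMN} showed that new resonances of bounded height stay in $\{\Re(s)\le\delta/2+o(1)\}$.
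\item For abelian covers, Jakobson, Naud and Soares \cite{JNS} showed that the resonances near $\delta$ are real and equidistribute with respect to an absolutely continuous measure. Their proof uses the characters of the covering group.
\end{itemize}
It is natural to ask where the bulk of the resonances begins in a general family, what it looks like there, and which families behave like congruence covers. We answer these questions, except that we do not describe the edge when the covers converge to $\hh$.

Let $X_n=\Gamma_n\backslash\hh$ be a cover of degree $d_n$. The stabilizer of a uniformly chosen point of $\Gamma/\Gamma_n$ is a random subgroup of $\Gamma$, whose law we denote by $\nu_n$. This is a conjugation invariant probability measure on the compact set of subgroups of $\Gamma$, viewed inside $\{0,1\}^\Gamma$. Such measures are called {\it invariant random subgroups}. We say that $X_n$ {\it converges to} $\nu$ if $\nu_n\to\nu$ weakly. Every sequence of covers has a convergent subsequence. We call $\nu$ {\it trivial} if it is the Dirac mass at $\{1\}$, and we define
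$$\delta(\nu):=\mathop{\rm ess\,sup}_{H\sim\nu}\delta(H),\qquad \sigma_\nu:=\max(\delta/2,\delta(\nu)).$$
For a decreasing sequence of normal subgroups, $\delta(\nu)$ is the critical exponent of $\bigcap_n\Gamma_n$.

\begin{thm}\label{limit}
Assume that $X_n$ converges to $\nu$.
\begin{enumerate}
\item For all $\sigma>\sigma_\nu$ and $T\in\R$ we have $\mathcal M_{X_n}(\sigma,T)=o(d_n)$.
\item Suppose that $\nu$ is non-trivial, so that $\sigma_\nu=\delta(\nu)>\delta/2$. There are $\eta>0$ and a positive Radon measure $\mu_\nu$ on $(\sigma_\nu-\eta,\sigma_\nu]$, depending only on $X$ and $\nu$, such that
$$\lim_{n\to\infty}\frac1{d_n}\sum_{s\in\mathcal R_{X_n}}\varphi(s)=\int\varphi\,d\mu_\nu$$
for every continuous $\varphi$ with compact support in the disc $\{s\in\C:|s-\sigma_\nu|<\eta\}$. The point $\sigma_\nu$ lies in the support of $\mu_\nu$. In fact, for every $\sigma<\sigma_\nu$,
$$\liminf_{n\to\infty}\frac1{d_n}\#\big(\mathcal R_{X_n}\cap(\sigma,\delta]\big)>0.$$
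\end{enumerate}
\end{thm}

\noindent
The strict inequality $\delta(\nu)>\delta/2$ is due to Gekhtman and Levit \cite{GL}, and to Jaerisch \cite{Jae} for normal subgroups. If $\delta(\nu)>\half$, part (2) is a statement about eigenvalues. The point of the theorem is that it also holds when $\delta(\nu)\le\half$, and without any assumption on the covering groups. It shows that the density theorem of \cite{JN,PS} has a converse.

\begin{cor}\label{converse}
For any sequence of finite covers $X_n$ of $X$, the following are equivalent.
\begin{enumerate}
\item[(a)] For every $L$, the surface $X_n$ has $o(d_n)$ primitive closed geodesics of length at most $L$.
\item[(b)] For all $\sigma>\delta/2$ and $T\in\R$, we have $\mathcal M_{X_n}(\sigma,T)=o(d_n)$.
\item[(c)] For all $\sigma>\delta/2$, the surface $X_n$ has $o(d_n)$ real resonances in $[\sigma,\delta]$.
\end{enumerate}
Moreover, given $L,\kappa>0$ there exist $\epsilon,c>0$ with the following property. Every cover of degree $d$ with at least $\kappa d$ primitive closed geodesics of length at most $L$ has at least $cd$ real resonances in $[\delta/2+\epsilon,\delta]$.
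\end{cor}

\noindent
This is the analogue for resonances of the theorem of Ab\'ert, Glasner and Vir\'ag \cite{AGV} that Ramanujan graphs have essentially large girth.

\bigskip\noindent
The proofs rest on the fact that {\it real} resonances obey a variational principle, even below $\half$. Let $r$ be the distance to the core and put $x=1/\cosh r$. For $s>0$ consider, in the hyperbolic metric, the quadratic form
\begin{equation}\label{Qintro}
Q_s(g):=\int_X x^{2s}\big(|\nabla g|^2+s^2x^2g^2\big)\,dA-s\int_N g^2\,dA,
\end{equation}
with no boundary condition at infinity. We will see that $s$ is a resonance exactly when $Q_s$ is degenerate. The resonant states are then the functions $x^sg$ with $g$ in the kernel. Each negative direction of $Q_s$ forces a real resonance larger than $s$. Our second theorem bounds these directions by the Euler characteristic $\chi(X)$.

\begin{thm}\label{topo}
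For every $s>0$, a space on which $Q_s\le0$ has dimension at most $|\chi(X)|$. Moreover:
\begin{enumerate}
\item The resonant states at any $s\in(0,\delta)$ form a space of dimension at most $|\chi(X)|-1$.
\item If $X$ is a three-funnel surface or a funneled torus, then $\delta$ is the only positive real zero of its Selberg zeta function.
\item If $X$ has $k$ eigenvalues in $(0,\frac14)$, it has at least $k-1$ real resonances in $(0,\half]$.
\end{enumerate}
\end{thm}

\noindent
For $s>\half$ the first assertion is the bound on small eigenvalues due to Otal and Rosas \cite{OR} in finite area, and to Ballmann, Matthiesen and Mondal \cite{BMM} in general. We follow their strategy, which goes back to S\'evennec \cite{Sev}, and apply the Borsuk--Ulam theorem to nodal domains.

The form $Q_s$ is modelled on the Bethe Hessian of a graph, whose negative eigenvalues detect real eigenvalues of the non-backtracking matrix \cite{SKZ,SZ,McK}. In the funnels it is a weighted energy of the type used by Caffarelli and Silvestre \cite{CS}. The use of Hilbert--Schmidt determinants in part (1) of Theorem \ref{limit} comes from \cite{Naud,JN}. Our results count resonances up to $o(d_n)$. They do not decide the conjecture of \cite{JN} on individual resonances of congruence covers.

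The paper is organized as follows. In \S2 we relate $Q_s$ to the resolvent and determine its sign on infinite covers. Theorem \ref{limit} and Corollary \ref{converse} are proved in \S3. The main step there is to show that, after a perturbation of rank $o(d_n)$, the form is monotone in $s$ on its low energy states. Theorem \ref{topo} is proved in \S4. An approximation result for eigenvalue counts is left to the appendix.

\section{Quadratic forms and real resonances}

Constants may depend on $X$, but never on the cover.

\subsection{The geometric setting}
We fix Schottky generators of the free group $\Gamma$ and write $\len(\gamma)$ for the word length. Let $\CC\subset\hh$ be the convex hull of the limit set. Fix $o\in\CC$ and put $|\gamma|=d(o,\gamma o)$. The orbit map is a quasi-isometric embedding of the Cayley tree, so
\begin{equation}\label{words}
|\gamma|\ge c\,\len(\gamma)-C,\qquad |uv|\ge|u|+|v|-C\quad\text{if the word $uv$ is reduced.}
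\end{equation}
The series $P(\sigma)=\sum_{\gamma\in\Gamma}e^{-\sigma|\gamma|}$ converges for $\sigma>\delta$. For a subgroup $H$ we set $X_H=H\backslash\hh$ and $N_H=H\backslash\CC$. We always use the hull $\CC$ of $\Gamma$, so $N_H$ is not compact if $H$ has infinite index.

Let $\pi:\hh\to\CC$ be the nearest point projection, $r=d(z,\pi z)$ and $x=1/\cosh r$. Each component of $\hh\setminus\CC$ is a half-plane with Fermi coordinates $(r,\theta)$. Define $y\in[0,\pi/2)$ by $\cos y=x$. Multiplying the hyperbolic metric by $x^2$ does not change it on $\CC$, and turns each half-plane into a flat strip with metric $dy^2+d\theta^2$. This is Thurston's grafted metric, and $\pi$ is $1$-Lipschitz for it. From now on $\nabla$, ${\rm div}$ and the area $dm=x^2dA$ refer to this metric, while $\Delta$ remains the positive hyperbolic Laplacian.

Let $z$ lie in one of the half-planes, and let $p\in\CC$ have coordinates $(-r_p,\theta_p)$ with $r_p\geq0$. Hyperbolic trigonometry gives
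\begin{equation}\label{trig}
x\cosh d(z,p)=\cosh r_p\cosh(\theta-\theta_p)+\sin y\,\sinh r_p .
\end{equation}
The first term on the right is $\cosh d(\pi z,p)$. Hence for all $z\in\hh$ and $p\in\CC$,
\begin{equation}\label{proj}
\cosh d(\pi z,p)\le x\cosh d(z,p)\le2\cosh d(\pi z,p).
\end{equation}

\subsection{The local form}
Let $s>0$. We denote by $W_s(X_H)$ the space of $g\in H^1_{loc}(X_H)$ such that $g$ and $\nabla g$ lie in $L^2(x^{2s}dm)$. On this space we consider the closed form
$$Q_s(g)=\int_{X_H}\big(|\nabla g|^2+(s^2-s{\bf 1}_{N_H})g^2\big)x^{2s}dm,$$
which is \eqref{Qintro} when $H=\Gamma$. It defines a self-adjoint operator $T_s^H\ge-\frac14$ on $L^2(x^{2s}dm)$. The function $x^s$ is $C^1$, and a direct computation gives
$$(\Delta-s(1-s))x^s=(s^2-s{\bf 1}_{\CC})x^{s+2}.$$
It follows that $T_s^H$ acts as the differential operator
\begin{equation}\label{conj}
h\mapsto x^{-s-2}(\Delta-s(1-s))(x^sh).
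\end{equation}
In particular $Q_s(F/x^s)=\langle(\Delta-s(1-s))F,F\rangle_{L^2(dA)}$ for $F\in C_0^\infty$.

Integrating $\partial_yg$ and using Cauchy--Schwarz gives
\begin{equation}\label{tail}
\int_{\{x<\epsilon\}}g^2x^{2s}dm\le C_s\,\epsilon\,\|g\|_{W_s}^2 .
\end{equation}
By Rellich's theorem, $T_s^H$ therefore has discrete spectrum when $H$ has finite index. Its eigenfunctions lie in $H^2_{loc}$, so they are continuous.

\subsection{Reduction to the core}
Let $Y$ be a finite cover of $X$, with core $N_Y$, and allow $s$ to be complex with $\Re(s)>0$. In a funnel with boundary length $\ell$ we expand functions in the modes $e^{i\omega\theta}$, $\omega\in\frac{2\pi}\ell\Z$. The function $x^sv(y)e^{i\omega\theta}$ is annihilated by $\Delta-s(1-s)$ when
$$v''-2s\tan y\;v'-(s^2+\omega^2)v=0.$$
The {\it outgoing} solution is the one that is regular at $y=\pi/2$, namely
$$v(y)={}_2F_1\big(\tfrac{s+i\omega}2,\tfrac{s-i\omega}2;s+\tfrac12;\cos^2y\big).$$
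Write $\EG$ for Euler's function. Gauss's connection formula shows that $v(0)\ne0$ and
$$\Lambda_s(\omega):=-\frac{v'(0)}{v(0)}=2\,\frac{\EG(\frac{s+1+i\omega}2)\,\EG(\frac{s+1-i\omega}2)}{\EG(\frac{s+i\omega}2)\,\EG(\frac{s-i\omega}2)}.$$
This is holomorphic in $\Re(s)>0$ and positive for real $s$. By Stirling's formula it equals $|\omega|+O(1)$, locally uniformly in $s$. We define a form on $H^1(N_Y)$, and a bounded operator $A(s)$ on the same space, by
\begin{multline*}
\langle A(s)f,h\rangle_{H^1}=q_s(f,h):=\int_{N_Y}\big(\nabla f\cdot\nabla\bar h-s(1-s)f\bar h\big)dA\\
+\sum_{\rm funnels}\ell\sum_\omega\Lambda_s(\omega)\widehat f(\omega)\overline{\widehat h(\omega)}.
\end{multline*}
Here $\widehat f$ denotes the Fourier coefficients of the boundary values.

The family $A(s)$ is holomorphic, and it is the sum of a coercive and a compact operator. Collars of $\partial N$ lift to $Y$, so the trace inequality holds with a constant independent of $Y$. Thus $A(s)$ and its derivatives are locally bounded in $s$, {\it uniformly in $Y$}. For real $s$ the operator $A(s)$ is self-adjoint, and
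\begin{equation}\label{garding}
q_s(f)\ge\|\nabla f\|^2_{L^2}-s(1-s)\|f\|^2_{L^2}.
\end{equation}

For real $s$, let $\mathcal Ef$ be the extension of $f$ to $Y$ by outgoing solutions $v(y)e^{i\omega\theta}$. Since $v'=O(x)$, integration by parts produces no term at $y=\pi/2$. It shows that $Q_s(\mathcal Ef)=q_s(f)$, and that $\mathcal Ef$ is $Q_s$-orthogonal to every element of $W_s$ that vanishes on $N_Y$. On those elements $Q_s$ is positive definite. Therefore $Q_s$ and $q_s$ have the same number ${\rm ind}_Y(s)$ of negative directions, and $\mathcal E$ identifies their kernels. The functions $x^s\mathcal Ef$ with $f\in\ker A(s)$ are the outgoing solutions of $\Delta u=s(1-s)u$, which we call {\it resonant states}.

The multiplicity $m_Y(\zeta)$ of a resonance is the dimension of the sum of the ranges of the polar Laurent coefficients of $R_Y$ at $\zeta$. For $\Re(\zeta)>0$ it equals the rank of the residue, and also the order of vanishing of the Selberg zeta function $Z_Y$. See \cite{PP,BJP} and \cite[Chapters 8 and 10]{Bor}.

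\begin{propo}\label{minmax}
Let $Y$ be a finite cover of $X$.
\begin{enumerate}
\item For $\Re(\zeta)>0$, the number $m_Y(\zeta)$ is the dimension of the sum of the ranges of the polar coefficients of $A(s)^{-1}$ at $\zeta$. In particular $\zeta$ is a resonance if and only if $\ker A(\zeta)\neq0$, and $m_Y(\zeta)\ge\dim\ker A(\zeta)$.
\item For real $s>0$, there are at least ${\rm ind}_Y(s)$ real resonances in $(s,\delta]$, and at least ${\rm ind}_Y(s)-1$ in $(0,s)$.
\end{enumerate}
\end{propo}

\noindent{\it Proof.}
For $s>1$ the operator $A(s)$ is invertible by \eqref{garding}. If $\phi\in L^2(N_Y)$, then $F=R_Y(s)\phi$ is square integrable, so its modes in the funnels are outgoing. Green's formula gives $q_s(F,h)=\langle\phi,h\rangle_{L^2}$ for all $h$. Let $\iota:H^1(N_Y)\to L^2(N_Y)$ be the inclusion. By meromorphic continuation,
$${\bf 1}_{N_Y}R_Y(s){\bf 1}_{N_Y}=\iota A(s)^{-1}\iota^*,\qquad \Re(s)>0.$$
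The polar coefficients of $R_Y$ at $\zeta$ have finite rank. Their kernels are annihilated in each variable by a power of $\Delta-\zeta(1-\zeta)$, so they are real analytic. Restriction to $N_Y$ therefore does not change the dimension of the sum of their ranges. As $\iota$ is injective and $\iota^*$ has dense range, the first claim follows.

If $A(\zeta)f=0$, write $A(s)f=(s-\zeta)h(s)$ with $h$ holomorphic. Then $f$ is the residue of $A(s)^{-1}h(s)$ at $\zeta$, so it lies in the sum of the polar ranges. This proves (1).

Let $\lambda_0(s)\le\lambda_1(s)\le\dots$ be the eigenvalues of $q_s$ relative to $L^2(N_Y)$. They are continuous in $s$. By \eqref{garding} they are all positive for $s>1$. By the same inequality and the Poincar\'e inequality, $\lambda_1(s)>0$ for small $s>0$. So if $\lambda_j(s)<0$, then $\lambda_j$ vanishes somewhere to the right of $s$, and for $j\geq1$ also somewhere in $(0,s)$. If $k$ of these functions vanish at $\zeta$, then $m_Y(\zeta)\ge k$ by (1). $\square$

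\subsection{The sign of the form on infinite covers}
We use positive sub- and supersolutions, in the spirit of Patterson--Sullivan theory. Let $w>0$ be smooth on $X_H$, and put
$$h=w/x^s,\qquad V=\nabla\log h,\qquad U_w=\frac{(\Delta-s(1-s))w}{x^2w}.$$
We call $w$ {\it admissible} if $V$ is bounded, $\partial_y\log h=O(x)$ in the strips, and $U_w$ does not change sign.

\begin{lem}\label{hardy}
If $w$ is admissible, then for all $g\in W_s(X_H)$,
$$Q_s(g)=\int_{X_H}\big(|\nabla g-gV|^2+U_wg^2\big)x^{2s}dm.$$
\end{lem}

\noindent{\it Proof.}
By \eqref{conj}, ${\rm div}(x^{2s}V)=x^{2s}(s^2-s{\bf 1}_{N_H}-U_w-|V|^2)$. Multiply by $\psi g^2$, where $\psi$ is a compactly supported Lipschitz cutoff, and integrate by parts. We get the stated identity with a factor $\psi$ in both integrands, up to the error $\int g^2(V\cdot\nabla\psi)x^{2s}dm$.

Take for $\psi$ the product of a cutoff to $\{x\ge\epsilon\}$ and a cutoff to $\{d(\pi z,Ho)\le1/\epsilon\}$. Because $\partial_y\log h=O(x)$, the function $V\cdot\nabla\psi$ is bounded independently of $\epsilon$. Its support leaves every compact set, so the error tends to $0$. The term containing $U_w$ converges by monotone convergence. $\square$

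\bigskip
For $p\in\CC$ let $w_p(z)=(\cosh d(z,p))^{-s}$. Then
\begin{equation}\label{source}
(\Delta-s(1-s))w_p=s(s+1)(\cosh d(z,p))^{-s-2}>0.
\end{equation}
By \eqref{trig}, the function $h=w_p/x^s$ satisfies $|\nabla\log h|\le2s$ and $|\partial_y\log h|\le sx$. These two bounds pass to positive combinations. Letting $p$ tend to a limit point $\xi$, they also pass to the power $\mathsf P(z,\xi)^s$ of the Poisson kernel.

\begin{propo}\label{sign}
Let $H$ be a subgroup of $\Gamma$.
\begin{enumerate}
\item If $H$ is trivial or cyclic, then $Q_s(g)>0$ for all $s>0$ and all non-zero $g\in W_s(X_H)$.
\item If $\max(\delta/2,\delta(H))\le\sigma<s\le2$, then, with constants independent of $H,\sigma,s$,
$$\sum_{\gamma\in H}e^{-s|\gamma|}\le\frac{C\,P(s+\sigma)}{s-\sigma},\qquad T_s^H\ge\frac{c\,(s-\sigma)}{P(s+\sigma)}.$$
\item If $\delta/2<s<\delta(H)$, or if $H=\Gamma$ and $0<s<\delta$, then $Q_s$ takes a negative value on $W_s(X_H)$.
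\end{enumerate}
\end{propo}

\noindent{\it Proof.}
(1) The series $w=\sum_{\gamma\in H}w_{\gamma o}$ converges for every $s>0$. It is admissible with $U_w>0$, and Lemma \ref{hardy} applies.

(2) Put $t=(s+\sigma)/2$ and $K=P(s+\sigma)/(s-\sigma)$. We claim that for $\alpha\in\Gamma$,
\begin{equation}\label{convol}
\sum_{\beta\in\Gamma}e^{-s|\beta|}e^{-t|\beta^{-1}\alpha|}\le CKe^{-t|\alpha|}.
\end{equation}
Write $\beta=uv$, where $u$ is the longest common prefix of $\alpha$ and $\beta$. By \eqref{words} we have $|\beta|\ge|u|+|v|-C$ and $|\beta^{-1}\alpha|\ge|v|+|\alpha|-|u|-C$. Each term is thus at most
$$Ce^{-t|\alpha|}e^{-(s-t)|u|}e^{-(s+t)|v|}.$$
The sum over the prefixes $u$ of $\alpha$ is $O(1/(s-t))$, and the sum over $v$ is at most $P(s+\sigma)$. This proves the claim.

Since $t>\delta(H)$, the function $\Psi(\beta)=\sum_{\gamma\in H}e^{-t|\gamma^{-1}\beta|}$ is finite. It is left $H$-invariant, and \eqref{convol} gives
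\begin{equation}\label{schur}
\sum_{\beta\in\Gamma}\Psi(\beta)e^{-s|\alpha^{-1}\beta|}\le CK\Psi(\alpha).
\end{equation}
Taking $\alpha=1$ and keeping only the terms with $\beta\in H$ yields the first bound.

Now let $w=\sum_{\beta}\Psi(\beta)w_{\beta o}$, an admissible function on $X_H$. Given $z$, choose $\alpha$ with $\alpha o$ at bounded distance from $\pi z$. By \eqref{proj} and \eqref{schur}, $w(z)\le CKx^s\Psi(\alpha)$. Keeping only the term $\beta=\alpha$ and using \eqref{source}, we get $(\Delta-s(1-s))w(z)\ge cx^{s+2}\Psi(\alpha)$. Hence $U_w\ge c/K$, and Lemma \ref{hardy} gives the second bound.

(3) The exponent $\delta(H)$ is the supremum of the exponents of the finitely generated subgroups of $H$ \cite{Sul}. Choose such a subgroup $H'$ with $\delta'=\delta(H')>s$, and take $H'=\Gamma$ in the second case. The group $H'$ is convex co-compact. Let $\mu$ be its Patterson--Sullivan measure and
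$$u(z)=\int\mathsf P(z,\xi)^{\delta'}d\mu(\xi).$$
This function is $H'$-invariant and satisfies $\Delta u=\delta'(1-\delta')u$. As $\mu$ is not a point mass, the hyperbolic length $\rho$ of the gradient of $\log u$ is strictly less than $\delta'$. With $a=s/\delta'\in(0,1)$ and $w=u^a$, we compute
$$(\Delta-s(1-s))w=-a(1-a)(\delta'^2-\rho^2)w<0.$$
Since $h=w/x^s=(u/x^{\delta'})^a$, the function $w$ is admissible.

We check that $h\in W_s(X_{H'})$. By \eqref{proj}, $h(z)\le h(\pi z)$. The same inequality for the convex hull of the limit set of $H'$, on which $u$ is bounded, gives $u(z)\le Ce^{-\delta'd(z,H'o)}$. Here and in the next line $C$ depends on $H'$. Representing each coset $H'\beta$ by an element with minimal $|\beta|$, we find
$$\int_{X_{H'}}h^2x^{2s}dm\le C\sum_{H'\beta}e^{-2s|\beta|}.$$
This is finite if $s>\delta/2$ or if $H'=\Gamma$. Also $|\nabla h|\le Ch$. Lemma \ref{hardy} with $g=h$ now gives $Q_s(h)<0$.

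Finally, define $g$ on $X_H$ as the $\ell^2$ norm of $h$ over the fibres of $X_{H'}\to X_H$. This preserves the zeroth order terms of $Q_s$ and does not increase the gradient term. So $Q_s(g)<0$. $\square$

\section{Limit multiplicities and proof of the first theorem}

In this section $X_n$ converges to $\nu$. We will use the following approximation result for the self-adjoint operators $T_s$, which is proved in the appendix.

\begin{propo}\label{approx}
Fix $s>0$ and $\lambda\in\R$.
\begin{enumerate}
\item If $T_s^H\ge\lambda$ for $\nu$-almost every $H$, then for each $\lambda'<\lambda$ the operator $T_s^{\Gamma_n}$ has $o(d_n)$ eigenvalues below $\lambda'$.
\item If $\inf{\rm Sp}(T_s^H)<\lambda$ with positive $\nu$-probability, then there is $c>0$ such that $T_s^{\Gamma_n}$ has at least $cd_n$ eigenvalues below $\lambda$ for all large $n$.
\end{enumerate}
\end{propo}

We also need a form of Jensen's formula.

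\begin{lem}\label{jensen}
Let $\mathcal V\subset\C$ be open and connected, $p\in\mathcal V$, and $K\subset\mathcal V$ compact. There are a compact set $K'\subset\mathcal V$ containing $p$ and a constant $C$ with the following property. If $F$ is holomorphic on $\mathcal V$, $\log|F|\le a$ on $K'$ and $\log|F(p)|\ge-a$, then $F$ has at most $Ca$ zeros in $K$.
\end{lem}

\noindent{\it Proof.}
Let $K'$ be the closure of a smooth domain, relatively compact in $\mathcal V$, that contains $K$ and $p$. Let $G$ be its Green function. The Poisson--Jensen formula gives $\sum G(p,z)\le2a$, where the sum runs over the zeros of $F$ in the domain. Since $G(p,\cdot)$ has a positive lower bound on $K$, the lemma follows. $\square$

\subsection{Density zero to the right of $\sigma_\nu$}\label{right}
We recall the transfer operator; see \cite{JN,JNS,PS}. Let $\D_1,\dots,\D_{2p}$ be the Schottky discs. Let $\gamma_j$ be the generator, or inverse generator, that contracts every disc other than $\D_j$. On the Bergman space of $\bigcup_j\D_j$ with values in $\ell^2(\Gamma/\Gamma_n)$, set
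$$\lt_sF(z,i)=\sum_{k\ne j}\gamma_k'(z)^sF(\gamma_kz,\gamma_ki),\qquad z\in\D_j,\ i\in\Gamma/\Gamma_n.$$
Then $\det(I-\lt_s)=Z_{X_n}(s)$, and the trace norm of $\lt_s$ is $O(d_n)$ locally uniformly in $s$. On $\D_j$, the operator $\lt_s^m$ is a sum over the reduced words $\alpha$ of length $m$ that do not end with $\gamma_j$. Each such word maps $\D_j$ into a fixed compact subset of the discs. For $s$ in a compact set it satisfies $|\alpha'(z)^s|\le Ce^{-\Re(s)|\alpha|}$ on $\D_j$.

Let $K$ be a compact subset of $\mathcal V=\{\Re(s)>\sigma_\nu\}$. Take $K'$ from Lemma \ref{jensen} with $p=2$, and choose $\sigma\in(\sigma_\nu,2]$ with $\Re(s)\geq\sigma$ on $K'$. With $B$ the Bergman kernel, $\|\lt_s^m\|_{HS}^2$ equals
$$\sum_j\sum_{\alpha,\beta}\#\{i:\alpha i=\beta i\}\int_{\D_j}\alpha'(z)^s\,\overline{\beta'(z)^s}\,B(\alpha z,\beta z)\,d^2z.$$
The kernel is bounded at these points. So, uniformly on $K'$,
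$$\frac1{d_n}\|\lt_s^m\|_{HS}^2\le C\sum_{\len(\alpha)=\len(\beta)=m}\nu_n(\beta^{-1}\alpha\in H)\,e^{-\sigma(|\alpha|+|\beta|)}.$$
Let $u$ be the longest common prefix of $\alpha$ and $\beta$, and put $\gamma=\beta^{-1}\alpha$. The pair $(u,\gamma)$ determines $(\alpha,\beta)$. We have $\len(\gamma)=2(m-\len(u))$ and $|\alpha|+|\beta|\ge2|u|+|\gamma|-C$. For fixed $m$ the sum is finite, so we may pass to the limit:
$$\limsup_{n\to\infty}\ \sup_{s\in K'}\frac1{d_n}\|\lt_s^m\|_{HS}^2\le C\epsilon_m,\qquad \epsilon_m:=\sum_{j=0}^ma_jb_{m-j},$$
where
$$a_j=\sum_{\len(u)=j}e^{-2\sigma|u|},\qquad b_k=\sum_{\len(\gamma)=2k}\nu(\gamma\in H)\,e^{-\sigma|\gamma|}.$$
The sequence $(a_j)$ is summable because $2\sigma>\delta$. The sequence $(b_k)$ is summable because the first bound of Proposition \ref{sign}(2) is uniform in $H$. Hence $\epsilon_m\to0$.

Consider the regularized determinant $F(s)=\det_2(I-\lt_s^m)$. Since $I-\lt_s$ is a factor of $I-\lt_s^m$, the function $F$ vanishes at each resonance to at least its multiplicity. We have $\log|F|\le\half\|\lt_s^m\|^2_{HS}$. For large $m$ we also have $\|\lt_2^m\|\le\half$, independently of $n$, and then $\log|F(2)|\ge-\|\lt_2^m\|_{HS}^2$. Lemma \ref{jensen} gives
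$$\limsup_{n\to\infty}\frac1{d_n}\#(\mathcal R_{X_n}\cap K)\le C\epsilon_m .$$
Letting $m\to\infty$ proves part (1) of Theorem \ref{limit}.

\subsection{Non-real resonances near the edge}
Assume from now on that $\nu$ is non-trivial. We use the following result \cite[Theorem 1.1]{GL}. Let $G$ be a closed non-elementary group of isometries of a proper geodesic Gromov hyperbolic space, acting co-compactly and containing a uniform lattice. If an invariant random subgroup of $G$ is almost surely discrete and infinite, then its critical exponent is almost surely larger than half the dimension of the boundary. We apply this to $\Gamma$ acting on $\CC$, with $\nu$ conditioned on $H\ne\{1\}$. It gives $\sigma_\nu=\delta(\nu)>\delta/2$.

\begin{propo}\label{offaxis}
There is $\eta>0$, depending only on $X$ and $\sigma_\nu$, such that every compact subset of $\{|s-\sigma_\nu|<\eta,\ \Im(s)\ne0\}$ contains $o(d_n)$ resonances of $X_n$.
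\end{propo}

\noindent{\it Proof.}
Write $A(s)$ for the operator of \S2.3 on $X_n$. Fix $M\ge1$ that bounds $A$, $A'$ and $A''$ on the rectangle $[\sigma_\nu/2,3]+i[-1,1]$, for all $n$.

\medskip\noindent{\it Step 1: a linear lower bound.}
Since $2\sigma_\nu>\delta$, Proposition \ref{sign}(2) gives $T_s^H\ge c(s-\sigma_\nu)$ for $s\in(\sigma_\nu,2]$ and $\nu$-almost every $H$. Here $c>0$ is independent of $s$. Apply Proposition \ref{approx}(1) to the extensions $\mathcal Ef$. We find that
$$q_s(f)\ge\tfrac c2(s-\sigma_\nu)\|f\|^2_{L^2}$$
on a subspace of codimension $o(d_n)$. By \eqref{garding} we may replace the $L^2$ norm by the $H^1$ norm, at the cost of a constant. So there is $c_1\in(0,\half]$ such that, for each fixed $s\in(\sigma_\nu,2]$, the spectral projector $\Pi_s$ of $A(s)$ onto $(-\infty,c_1(s-\sigma_\nu))$ has rank $o(d_n)$.

Set
$$t=\frac{c_1}M,\qquad\eta=\min\Big(\frac{c_1t}{8M},\frac{\sigma_\nu}2\Big),\qquad\kappa=\frac{c_1\eta}{8M}.$$
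Choose a finite $\kappa$-dense subset $S$ of the segment $J=[\sigma_\nu+\eta/2,2]$ that contains $\sigma_\nu+t$. Let $\Pi$ be the orthogonal projector onto the sum of the ranges of the $\Pi_s$ with $s\in S$. Its rank is $k=o(d_n)$. The operator $B(s)=A(s)+2M\Pi$ satisfies
\begin{equation}\label{Bpos}
B(s)\ge c_1(s-\sigma_\nu)\qquad\text{for }s\in S.
\end{equation}

\medskip\noindent{\it Step 2: $B(s)$ is invertible off the axis.}
Let $s=\sigma_\nu+z$ with $|z|<\eta$, and let $f$ be a unit vector. Consider the real numbers $b=\langle B(\sigma_\nu)f,f\rangle$ and $a=\langle A'(\sigma_\nu)f,f\rangle$. Taylor's formula and \eqref{Bpos} at $\sigma_\nu+t$ give
$$b+ta\ge c_1t-Mt^2/2=c_1t/2.$$
If $b\ge c_1t/4$, then $\Re\langle B(s)f,f\rangle\ge c_1t/4-M\eta\ge c_1t/8$. Otherwise $a\ge c_1/4$, and $\Re\langle A'f,f\rangle\ge c_1/8$ throughout the disc. In that case we integrate vertically from the real axis, where $\langle Bf,f\rangle$ is real, and get $|\Im\langle B(s)f,f\rangle|\ge c_1|\Im(s)|/8$. In both cases
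$$|\langle B(s)f,f\rangle|\ge\frac{c_1}8|\Im(s)|.$$
Hence $\|B(s)^{-1}\|\le8/(c_1|\Im(s)|)$ for non-real $s$ in the disc.

If $s$ is within distance $\kappa$ of $J$, then \eqref{Bpos} gives $\Re\,B(s)\ge c_1\eta/2-2M\kappa=c_1\eta/4$. Let $\mathcal V$ be the union of the two open half-discs and the open $\kappa$-neighbourhood of $J$. This set is connected. We have shown that $B(s)^{-1}$ is locally bounded on $\mathcal V$, uniformly in $n$.

\medskip\noindent{\it Step 3: a determinant of size $k$.}
On the range of $\Pi$ define $\Phi(s)=I-2M\Pi B(s)^{-1}\Pi$. Then
$$A^{-1}=B^{-1}+2M\,B^{-1}\Pi\,\Phi^{-1}\,\Pi B^{-1}.$$
Put $\Phi$ in local Smith normal form at a point $\zeta\in\mathcal V$. This shows that the polar coefficients of $A^{-1}$ at $\zeta$ have their ranges in a space of dimension at most ${\rm ord}_\zeta\det\Phi$. By Proposition \ref{minmax}(1), $m_{X_n}(\zeta)\le{\rm ord}_\zeta\det\Phi$.

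On compact subsets of $\mathcal V$ we have $\log|\det\Phi|\le Ck$. At $s=2$ we have $A(2)\ge I$ and $\Phi(2)^{-1}=I+2M\Pi A(2)^{-1}\Pi$, so that $\log|\det\Phi(2)|\ge-k\log(1+2M)$. By Lemma \ref{jensen}, each compact subset of $\mathcal V$ contains $O(k)=o(d_n)$ resonances. $\square$

\subsection{End of the proof}
Consider the subharmonic functions $u_n=d_n^{-1}\log|Z_{X_n}|$. The trace norm bound shows that they are locally bounded above, uniformly in $n$. For $\Re(s)>\delta$ the trace formula for $\lt_s$ reads
$$u_n(s)=-\Re\sum_\gamma\frac{\nu_n(\gamma\in H)}{\len(\gamma)}\,\frac{e^{-s\ell(\gamma)}}{1-e^{-\ell(\gamma)}}.$$
The sum runs over the non-trivial cyclically reduced words, and $\ell(\gamma)$ is the translation length. By dominated convergence, $u_n$ converges on this half-plane to a function that depends only on $\nu$. It follows that $(u_n)$ is precompact in $L^1_{loc}(\C)$ \cite[Theorem 4.1.9]{Hor}.

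Let $u$ be the limit of a subsequence. On $\{\Re(s)>0\}$, the Riesz measure of $u$ is the limit of the normalized counting measures of the resonances along that subsequence. Put
$$\mathcal U=\{\Re(s)>\sigma_\nu\}\cup\{|s-\sigma_\nu|<\eta\},\qquad I=(\sigma_\nu-\eta,\sigma_\nu].$$
By \S\ref{right} and Proposition \ref{offaxis}, $u$ is harmonic on $\mathcal U\setminus I$. This open set is connected and contains $\{\Re(s)>\delta\}$. So $\nu$ determines $u$ on $\mathcal U\setminus I$, and hence almost everywhere on $\mathcal U$. The whole sequence $u_n$ therefore converges in $L^1_{loc}(\mathcal U)$. The counting measures converge on $\mathcal U$ to the Riesz measure $\mu_\nu$ of the limit, which is carried by $I$.

Now let $\delta/2<\sigma<\sigma_\nu$. With positive probability $\delta(H)>\sigma$, and then $T_\sigma^H$ has negative spectrum by Proposition \ref{sign}(3). By Proposition \ref{approx}(2), ${\rm ind}_{X_n}(\sigma)\ge cd_n$ for large $n$. By Proposition \ref{minmax}(2), the surface $X_n$ has at least $cd_n$ real resonances in $(\sigma,\delta]$. If also $\sigma>\sigma_\nu-\eta$, we conclude that $\mu_\nu([\sigma,\sigma_\nu])\ge c$. This completes the proof of Theorem \ref{limit}. $\square$

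\bigskip\noindent{\it Proof of Corollary \ref{converse}.}
The primitive closed geodesics of $X_n$ above a primitive class $[\gamma]$ correspond to the cycles of $\gamma$ on $\Gamma/\Gamma_n$. Only finitely many classes have length at most $L$. So (a) holds if and only if $\nu_n(\gamma\in H)\to0$ for every $\gamma\ne1$, that is, if and only if $X_n$ converges to the trivial limit. Part (1) of Theorem \ref{limit} then gives (b), and (b) implies (c). If (a) fails, some subsequence has a non-trivial limit, and part (2) shows that (c) fails.

Suppose that the last assertion fails for some $L$ and $\kappa$. Choose a counterexample $X_n$ for $\epsilon=c=1/n$. A subsequence converges to a non-trivial $\nu$. This contradicts the last inequality of Theorem \ref{limit}, applied with any $\sigma\in(\delta/2,\sigma_\nu)$. $\square$

\section{Nodal domains and proof of the second theorem}

Fix $s>0$, and let $E$ be the real span of the eigenfunctions of $T_s^\Gamma$ with eigenvalue at most $0$. This is a finite dimensional space of continuous functions on $X$. By the min-max principle, the first assertion of Theorem \ref{topo} amounts to $\dim E\le|\chi(X)|$.

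\subsection{Convex hulls of nodal domains}
Let $g\in E$ be non-zero, and lift it to $\hh$. For a component $U$ of $\{g\ne0\}\subset\hh$, let $H_U$ be its stabilizer in $\Gamma$. We call $U$ {\it essential} if $H_U$ is non-elementary. In that case we write $C_U\subset\CC$ for the interior of the convex hull of the limit set of $H_U$.

\begin{lem}\label{nodal}
There is at least one essential component. If $U_1$ and $U_2$ are distinct essential components, then $C_{U_1}$ and $C_{U_2}$ are disjoint.
\end{lem}

\noindent{\it Proof.}
The components of $\{g\neq0\}$ in $X$ are the sets $H_U\backslash U$, and they also embed in $X_{H_U}$. The restrictions $g_U$ of $g$ to these sets belong to $W_s$, and $Q_s(g)=\sum Q_s(g_U)$. If no component were essential, each term would be positive by Proposition \ref{sign}(1). This is impossible because $Q_s(g)\le0$.

For the second claim, take $h_i\in H_{U_i}\setminus\{1\}$. Join a point $z\in U_i$ to $h_iz$ by a path in $U_i$. The translates of this path under the powers of $h_i$ form a curve in $U_i$ that joins the two fixed points of $h_i$. The two curves are disjoint, so the two pairs of fixed points do not separate each other on the circle. Such pairs are dense among pairs of points of the limit set $L_i$ of $H_{U_i}$. So no pair of points of $L_1$ separates a pair of points of $L_2$.

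Three distinct points of $L_2$ cut the circle into three open arcs, and $L_1$ can meet only one of them. Since $L_1$ has no isolated point, it lies in the closure of that arc. Therefore $C_{U_1}$ misses the closed ideal triangle spanned by the three points. These triangles cover $C_{U_2}$. $\square$

\bigskip
Since $\gamma C_U=C_{\gamma U}$, the lemma shows that the surfaces $H_U\backslash C_U$ embed disjointly in $N$. In particular they have finite area, so each $H_U$ is finitely generated \cite[Theorem 10.1.2]{Bea}. By the Gauss--Bonnet formula each area is a positive multiple of $2\pi$. Let $K^\pm(g)\subset N$ be the union of those surfaces for which $\pm g>0$ on $U$, and set
$$\mathsf m(g):=\frac1{2\pi}{\rm Area}\big(K^+(g)\cup K^-(g)\big)\in\{1,\dots,|\chi(X)|\}.$$

\begin{lem}\label{semi}
If $g'\in E$ is close enough to $g$, then $K^\pm(g)\subset K^\pm(g')$.
\end{lem}

\noindent{\it Proof.}
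There are finitely many essential components modulo $\Gamma$. For each of them, choose a point $z\in U$ and paths in $U$ from $z$ to its images under a finite generating set of $H_U$. The union of these paths is compact and connected, and $g$ has a constant sign on it. If $g'$ is close to $g$, it has the same sign there. The component $U'$ of $\{g'\ne0\}$ that contains $z$ is then fixed by the generators. So $H_U\subset H_{U'}$, and $C_U\subset C_{U'}$. $\square$

\subsection{Applying the Borsuk--Ulam theorem}
Let $\mathbb S$ be the unit sphere of $E$, and let $\mathbb S_k=\{g\in\mathbb S:\mathsf m(g)=k\}$. The map
$$g\mapsto\phi(g):={\bf 1}_{K^+(g)}-{\bf 1}_{K^-(g)}\in L^2(N)$$
is odd and never zero. It is locally constant on each $\mathbb S_k$. Indeed, the inclusions of Lemma \ref{semi} are equalities up to null sets when the total areas agree.

Choose one element in each pair $\{\phi,-\phi\}$ of values. Let $\mathbb S_k^+$ be the set of $g\in\mathbb S_k$ for which $\phi(g)$ is a chosen element, and let $\mathbb S_k^-=-\mathbb S_k^+$. These two sets partition $\mathbb S_k$, and neither meets the closure of the other. The function
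$$F_k(g)={\rm dist}(g,\mathbb S_k^-)-{\rm dist}(g,\mathbb S_k^+)$$
is therefore continuous and odd on $\mathbb S$, and does not vanish on $\mathbb S_k$. If $\mathbb S_k$ is empty we put $F_k=0$. Thus $(F_1,\dots,F_{|\chi(X)|})$ is an odd continuous map from $\mathbb S$ to $\R^{|\chi(X)|}\setminus\{0\}$. The Borsuk--Ulam theorem gives $\dim E\le|\chi(X)|$.

For $0<s<\delta$, the form $Q_s$ has a negative direction by Proposition \ref{sign}(3). Its kernel then has dimension at most $|\chi(X)|-1$, which is (1). If $\chi(X)=-1$ the kernel is zero, and (2) follows from Proposition \ref{minmax}(1).

For (3), take $s>\half$ so close to $\half$ that $(\half,s]$ contains no resonance. The $k$ eigenvalues then lie below $s(1-s)$. So $\Delta-s(1-s)$ is negative definite on a $k$-dimensional subspace of $C_0^\infty(X)$, and ${\rm ind}_X(s)\ge k$ by \eqref{conj}. Proposition \ref{minmax}(2) gives $k-1$ real resonances in $(0,s)$, and they lie in $(0,\half]$. $\square$

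\subsection{Final remarks}
When $\nu$ is trivial, which is the case for the congruence covers of \cite{JN}, the factor $P(s+\sigma)$ in Proposition \ref{sign}(2) blows up as $s$ tends to $\sigma=\delta/2$. The linear lower bound used in Proposition \ref{offaxis} is then lost, and our argument gives no limit measure near $\delta/2$. For non-trivial $\nu$, it says nothing about convergence away from the half-plane and the disc in Theorem \ref{limit}.

The eigenvalues $\lambda_j(s)$ are not monotone in $s$, as part (3) of Theorem \ref{topo} shows. That theorem bounds the number of them that can be non-positive, but not the number of times each one vanishes. We do not know whether the total number of real resonances in $(0,\delta]$ is $O(|\chi(X)|)$ uniformly in $X$.

\section{Appendix: convergence of eigenvalue counts}

We prove Proposition \ref{approx} by reducing it to matrices over the group ring. For these we use the moment method, as in \cite{Luck}. Let $F_0$ be a relatively compact fundamental domain for $\Gamma$ in $\CC$, and let $F=\pi^{-1}(F_0)$. Norms are taken in $L^2(x^{2s}dm)$. Put $K^H=(T_s^H+6)^{-1}$, and write $\widetilde K$ for this operator when $H$ is trivial.

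Let $f$ be supported in $F$, and let $g=\widetilde Kf$. The function $\psi(z)=\min(2d(\pi z,o),L)$ is bounded and satisfies $|\nabla\psi|\le2$. Testing the equation against $e^{2\psi}g$ gives
$$Q_s(e^\psi g)+6\|e^\psi g\|^2-\|\,|\nabla\psi|e^\psi g\|^2=\langle e^\psi f,e^\psi g\rangle .$$
The left side controls $\|e^\psi g\|_{W_s}^2$. Letting $L\to\infty$, we obtain
$$\|g\|_{W_s(\gamma F)}\le Ce^{-2|\gamma|}\|f\|.$$
These bounds are summable over $\Gamma$. So the sum of the $H$-translates of $g$ converges in $W_s(X_H)$ and solves the resolvent equation there. Identify $L^2(X_H)$ with $\ell^2(H\backslash\Gamma)\otimes L^2(F)$. Then
$$(K^Hf)_{H\beta}=\sum_{\gamma\in\Gamma}k_\gamma f_{H\beta\gamma},\qquad\sum_\gamma\|k_\gamma\|<\infty,$$
where the blocks $k_\gamma$ of $\widetilde K$ do not depend on $H$. They satisfy $k_\gamma^*=k_{\gamma^{-1}}$, and they are compact by \eqref{tail} and Rellich's theorem.

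Given $\epsilon>0$, keep a large finite symmetric set of $\gamma$, and replace $k_\gamma$ by $\widetilde k_\gamma=pk_\gamma p$ for a suitable orthogonal projector $p$ of finite rank. This gives self-adjoint operators $K_\epsilon^H$ with $\|K^H-K_\epsilon^H\|\le\epsilon$ for all $H$. We view them as acting on $\ell^2(H\backslash\Gamma)\otimes{\rm Ran}\,p$. For each $j$,
$$\frac1{d_n}{\rm Tr}\big((K_\epsilon^{\Gamma_n})^j\big)=\sum_{\gamma_1,\dots,\gamma_j}\nu_n(\gamma_1\cdots\gamma_j\in H)\,{\rm Tr}(\widetilde k_{\gamma_1}\cdots\widetilde k_{\gamma_j}).$$
This is a finite sum, so it converges as $n\to\infty$. Hence the normalized eigenvalue measures of $K_\epsilon^{\Gamma_n}$ converge weakly to $\tau=\int\tau_H\,d\nu(H)$. Here $\tau_H$ is the trace of the diagonal block, at the coset $H$, of the spectral measure of $K_\epsilon^H$.

Both statements are vacuous for $\lambda\le-\frac14$, so assume $\lambda>-\frac14$ and put $\kappa=(\lambda+6)^{-1}$. In case (1) we have $\|K^H\|\le\kappa$ almost surely, so $\tau$ is supported in $(-\infty,\kappa+\epsilon]$. By the min-max principle, $K^{\Gamma_n}$ has $o(d_n)$ eigenvalues above $\kappa+3\epsilon$. Since $\epsilon$ is arbitrary, (1) follows.

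In case (2), choose $\epsilon$ so that $\|K^H\|>\kappa+3\epsilon$ with positive probability. For such $H$, the spectral projector of $K_\epsilon^H$ onto $(\kappa+2\epsilon,\infty)$ is non-zero. It thus has a non-zero diagonal block at some coset $H\beta$, which means that $\tau_{\beta^{-1}H\beta}$ charges this interval. The measure $\nu$ is conjugation invariant and $\Gamma$ is countable, so $\tau((\kappa+2\epsilon,\infty))>0$. For large $n$ the operator $K_\epsilon^{\Gamma_n}$ therefore has at least $cd_n$ eigenvalues in this interval. Then $K^{\Gamma_n}$ has at least as many above $\kappa$, which proves (2). $\square$

\begin{thebibliography}{99}

\bibitem{7S} M. Ab\'ert, N. Bergeron, I. Biringer, T. Gelander, N. Nikolov, J. Raimbault and I. Samet. On the growth of $L^2$-invariants for sequences of lattices in Lie groups. {\em Ann. of Math. (2)}, 185:711--790, 2017.

\bibitem{AGV} M. Ab\'ert, Y. Glasner and B. Vir\'ag. The measurable Kesten theorem. {\em Ann. Probab.}, 44:1601--1646, 2016.

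\bibitem{BMM} W. Ballmann, H. Matthiesen and S. Mondal. Small eigenvalues of surfaces of finite type. {\em Compos. Math.}, 153:1747--1768, 2017.

\bibitem{Bea} A. F. Beardon. {\em The geometry of discrete groups}. Springer, 1983.

\bibitem{Bor} D. Borthwick. {\em Spectral theory of infinite-area hyperbolic surfaces}. Birkh\"auser, second edition, 2016.

\bibitem{BJP} D. Borthwick, C. Judge and P. A. Perry. Selberg's zeta function and the spectral geometry of geometrically finite hyperbolic surfaces. {\em Comment. Math. Helv.}, 80:483--515, 2005.

\bibitem{CS} L. Caffarelli and L. Silvestre. An extension problem related to the fractional Laplacian. {\em Comm. Partial Differential Equations}, 32:1245--1260, 2007.

\bibitem{CMN} I. Calder\'on, M. Magee and F. Naud. Spectral gap for random Schottky surfaces. arXiv:2407.21506.

\bibitem{DW} D. L. DeGeorge and N. R. Wallach. Limit formulas for multiplicities in $L^2(\Gamma\backslash G)$. {\em Ann. of Math. (2)}, 107:133--150, 1978.

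\bibitem{GL} I. Gekhtman and A. Levit. Critical exponents of invariant random subgroups in negative curvature. {\em Geom. Funct. Anal.}, 29:411--439, 2019.

\bibitem{Hor} L. H\"ormander. {\em The analysis of linear partial differential operators I}. Springer, 1983.

\bibitem{Jae} J. Jaerisch. A lower bound for the exponent of convergence of normal subgroups of Kleinian groups. {\em J. Geom. Anal.}, 25:298--305, 2015.

\bibitem{JN} D. Jakobson and F. Naud. Resonances and convex co-compact congruence subgroups of $PSL_2(\Z)$. arXiv:1409.2809.

\bibitem{JNS} D. Jakobson, F. Naud and L. Soares. Large covers and sharp resonances of hyperbolic surfaces. arXiv:1710.05666.

\bibitem{Luck} W. L\"uck. Approximating $L^2$-invariants by their finite-dimensional analogues. {\em Geom. Funct. Anal.}, 4:455--481, 1994.

\bibitem{McK} T. McKenzie. An Alon--Boppana bound for the non-backtracking operator. arXiv:2609.17529.

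\bibitem{Naud} F. Naud. Density and location of resonances for convex co-compact hyperbolic surfaces. {\em Invent. Math.}, 195:723--750, 2014.

\bibitem{OR} J.-P. Otal and E. Rosas. Pour toute surface hyperbolique de genre $g$, $\lambda_{2g-2}>1/4$. {\em Duke Math. J.}, 150:101--115, 2009.

\bibitem{PP} S. J. Patterson and P. A. Perry. The divisor of Selberg's zeta function for Kleinian groups. {\em Duke Math. J.}, 106:321--390, 2001.

\bibitem{PS} A. Pohl and L. Soares. Density of resonances for covers of Schottky surfaces. arXiv:1807.00299.

\bibitem{SKZ} A. Saade, F. Krzakala and L. Zdeborov\'a. Spectral clustering of graphs with the Bethe Hessian. arXiv:1406.1880.

\bibitem{Sev} B. S\'evennec. Multiplicity of the second Schr\"odinger eigenvalue on closed surfaces. {\em Math. Ann.}, 324:195--211, 2002.

\bibitem{SZ} L. Stephan and Y. Zhu. Community detection with the Bethe-Hessian. arXiv:2411.02835.

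\bibitem{Sul} D. Sullivan. The density at infinity of a discrete group of hyperbolic motions. {\em Inst. Hautes \'Etudes Sci. Publ. Math.}, 50:171--202, 1979.

\end{thebibliography}
\end{document}
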